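\documentclass[10pt, leqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{prop}[tw]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathsf{M}}
\newcommand{\h}{\mathsf{H}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\hr}{\mathsf{H}_{\mathbb{R}}}
\newcommand{\kr}{\mathsf{K}_{\mathbb{R}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\allowdisplaybreaks

\begin{document}

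\title{Classification of $q$-Araki-Woods factors of large finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q\neq0$. The $q$-Araki-Woods factor of a finite-dimensional orthogonal representation of $\R$ determines the whole representation, provided that its generator has sufficiently many eigenvalues in a fixed compact interval. Among such factors it also determines $q$, and its outer automorphism group retracts onto the group of second quantizations.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
The modular group of a full factor gives rise to the invariants $\mathrm{Sd}$ and $\tau$ of Connes \cite{Con}. For free Araki-Woods factors of non-trivial almost periodic representations, $\mathrm{Sd}$ is a complete invariant \cite{Shl}. Such a factor remembers the group generated by the eigenvalues, and forgets the eigenvalues themselves and their multiplicities. By \cite{OAI}, the dimension is forgotten for trivial representations too.

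Hiai's deformed factors $\Gamma_q(\hr,U_t)$, $-1<q<1$ \cite{Hiai}, are now known to be full \cite{HI, KSW, KW}, and the next problem is to classify them. We solve it for finite-dimensional representations which are large in the following sense. If $U_t=A^{it}$ and $R\geq1$, let $n_R(U)$ be the number of eigenvalues of $A$ in $[R^{-1},R]$, counted with multiplicity.

\begin{tw}\label{thm:main}
For $0<\kappa\leq\frac12$ and $R\geq1$ there is $n_0$ with the following property. Let $(\hr,U_t)$ and $(\kr,V_t)$ be finite-dimensional orthogonal representations of $\R$ with $n_R(U)\geq n_0$, let $\kappa\leq|q|\leq1-\kappa$, and let $|p|\leq|q|$. Then
\[\Gamma_q(\hr,U_t)\cong\Gamma_p(\kr,V_t)\]
if and only if $p=q$ and the two representations are equivalent.
\end{tw}

Nothing is assumed about the eigenvalues outside $[R^{-1},R]$, and they are recovered as well. For instance, given $q\neq0$, there is one integer $n$ such that $\Gamma_q(\hr\oplus\R^n,U_t\oplus1)$ is a complete invariant for all finite-dimensional representations $U$. If $n_R(V)\geq n_0$ and $\kappa\leq|p|\leq1-\kappa$, the condition $|p|\leq|q|$ can be dropped by symmetry.

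The representation can in fact be reconstructed functorially. Write $O(\hr)^U$ for the group of orthogonal operators commuting with $U$.

\begin{tw}\label{thm:out}
Let $q$ and $U$ be as in Theorem \ref{thm:main}, and let $\M=\Gamma_q(\hr,U_t)$, with vacuum state $\varphi$ and one-particle space $\h$. There is an isometry $\iota:\h\to L^2(\M)$ such that every class in $\Out(\M)$ contains exactly one automorphism $\Theta$ preserving $\varphi$ and $\iota(\h)$. The map $[\Theta]\mapsto\iota^{-1}\Theta\iota$ is a continuous homomorphism $\Out(\M)\to O(\hr)^U$, and it is a left inverse of second quantization.
\end{tw}

Let us place these statements among earlier results. In finite dimension, Guionnet-Shlyakhtenko \cite{GS} and Nelson \cite{Nel} showed that $\Gamma_q(\hr,U_t)\cong\Gamma_0(\hr,U_t)$ when $|q|$ is small in terms of $U$. The known differences from the free case concern infinite dimension. Following \cite{BCKW}, Caspers \cite{Cas} proved that $\Gamma_q(\ell^2)$ is not a free group factor for $q\neq0$. Ding and Tan \cite{DT} extended this to many type III factors, and Ding and Yang \cite{DY} proved that $\Gamma_q(\ell^2)$ determines $q$. All three proofs exploit the failure of a form of Ozawa's condition (AO), which does hold in finite dimension. For finite-dimensional representations, \cite{DT} distinguishes certain inclusions of factors. Isono \cite{Iso} showed, for fixed $q$ and almost periodic part of dimension at least two, that the joint measure class of $U$ is an invariant; in finite dimension this is again $\mathrm{Sd}$. The finite-dimensional isomorphism problem beyond small $|q|$ is recorded as open in \cite{DY}.

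Our argument starts from a familiar fact (see \cite{BKS, Sni, BCKW, DY}): for $n$ generators $X_i$, the average of the operators $\xi\mapsto X_i^*\xi X_i$ is close to $q^N$, where $N$ is the number operator. For finite $n$ this is only an approximation, and the work lies in drawing exact conclusions from it. We perturb the generators to a tuple $Y$, the \emph{core}, which solves a cubic equation exactly. The equation is a deformation of the Yang-Mills relations of \cite{CDV}. Linearizing it shows that $Y$ can move non-trivially only in bimodules on which its averaging operator has spectrum near $q$. We apply this to the malleable deformation, in the sense of Popa \cite{Pop}, which comes from a second description of the factor. An inequality for Connes fusion then turns out to be saturated, and its equality case moves $Y$ close to the second one-particle space. A further use of the equation shows that the two cores are exactly conjugate.

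The number $n_0$ comes from an argument by contradiction, and we do not estimate it. Some threshold is necessary by \cite{GS, Nel}. The method does not decide the case where both $n_R(U)$ and $n_R(V)$ are below the threshold for every $R$.

Section \ref{sec:prelim} fixes notation. In Section \ref{sec:tech} we construct the core and study the bimodules of the deformation. The theorems are proved in Section \ref{sec:main}.

\section{Preliminaries on $q$-Araki-Woods factors}\label{sec:prelim}
We refer to \cite{Hiai, KW} for the construction. All representations of $\R$ are finite-dimensional, and inner products are linear in the second variable. The numbers $\kappa$ and $R$ are fixed. The letter $C$ and the symbol $O(\cdot)$ denote constants and bounds depending only on them.

The factor $\M=\Gamma_q(\hr,U_t)$ acts in standard form on the $q$-Fock space $L^2(\M)=\F_q(\h)$, with vacuum vector $\Omega=\Omega_\varphi$. We write tensors as words and put $Q=q^N$. The left and right creation operators satisfy, for $e,e'\in\h$,
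\begin{equation}\label{eq:rel}
\begin{gathered}
c^*(e)c(e')-qc(e')c^*(e)=\la e,e'\ra=r^*(e)r(e')-qr(e')r^*(e),\qquad [c(e),r(e')]=0,\\
[c^*(e),r(e')]=\la e,e'\ra Q,\qquad Qc(e)=qc(e)Q,\qquad Qr(e)=qr(e)Q.
\end{gathered}
\end{equation}
The modular objects $J$ and $\Delta$ preserve $\h$, on which $\Delta$ has the eigenvalues of $A^{-1}$. We have $Jc(e)J=r(Je)$, and $\M$ is generated by the Wick operators $W(e)=c(e)+c^*(J\Delta^{1/2}e)$. The group $O(\hr)^U$ consists of the unitaries of $\h$ commuting with $J$ and $\Delta$.

Concatenation $\h^{\otimes_q^j}\otimes\h^{\otimes_q^k}\to\h^{\otimes_q^{j+k}}$ has norm at most $\prod_{l\geq1}(1-|q|^l)^{-1/2}$ \cite{Boz}. In particular
\begin{equation}\label{eq:row}
\Big\|\sum_ic(e_i)\xi_i\Big\|^2\leq C\sum_i\|\xi_i\|^2\qquad\text{for orthonormal }(e_i).
\end{equation}
The product of the Wick operators of two words is a sum over all partial pairings between their letters \cite{EP}. A pair $(e,e')$ contributes $\varphi(W(e)W(e'))$, and each crossing of a pair with another pair or with an unpaired letter contributes $q$.

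The right action on $L^2(\M)$ is $\xi y=Jy^*J\xi$. A unit vector $\eta$ in an $\M_1$-$\M_2$ bimodule has a \emph{left state} on $\M_1$ and a \emph{right state} on $\M_2$. We write $|\eta|$ for the vector in $L^2(\M_2)_+$ which implements the right state.

We shall quote three results.
\begin{enumerate}
\item[(K)] The $C^*$-algebra generated by the $c(e)$ on $\F_q(\h)$ is a Cuntz-Toeplitz algebra \cite{Kuz}. So it is nuclear, and its subalgebras are exact.
\item[(BO)] A binormal representation of $\M\odot\M^{\mathrm{op}}$ which is min-continuous on $\mathcal A\odot\mathcal A^{\mathrm{op}}$, for a weakly dense exact $C^*$-subalgebra $\mathcal A$, is min-continuous \cite[Lemma 9.2.9]{BO}.
\item[(D)] The unitaries of a diffuse von Neumann algebra are weakly dense in its unit ball \cite{Dye}.
\end{enumerate}

Let $\h_\lambda\subset\h$ be the eigenspace of $\Delta$ for $\lambda$, and let $\h_0$ be the sum of those with $R^{-1}\leq\lambda\leq R$. Put
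\[n=\dim\h_0=n_R(U),\qquad\varepsilon=n^{-1/4}.\]
A \emph{frame} is an orthonormal basis $(e_i)_{i\in I}$ of $\h_0$ with $\Delta e_i=\lambda_ie_i$ and $Je_i=e_{\bar i}$, where $\bar i=i$ if $\lambda_i=1$. The $\lambda_i$ are the \emph{weights}. We write $\E$ for the average over $I$, and an estimate \emph{in mean} on a family $(\xi_i)$ refers to $(\E\|\xi_i\|^2)^{1/2}$.

A \emph{tuple} is a family $(Y_i)_{i\in I}$ in $\M$ with $Y_i^*=Y_{\bar i}$ and $\sigma^\varphi_s(Y_i)=\lambda_i^{is}Y_i$. Then $Y_i\Omega=\lambda_i^{-1/2}\Omega Y_i$. The basic example is
\[X_i=\lambda_i^{-1/4}W(e_i)=\lambda_i^{-1/4}c(e_i)+\lambda_i^{1/4}c^*(e_{\bar i}).\]
For a tuple $Y$ we put
\[Y^i=\lambda_i^{1/2}Y_{\bar i},\qquad\Phi_Y(x)=\E\,Y^ixY_i,\qquad a=\Phi_Y(1).\]
Let $Y\subset\M_1$ and $Y'\subset\M_2$ be tuples with the same weights, and put $a'=\Phi_{Y'}(1)$. On any $\M_1$-$\M_2$ bimodule we define self-adjoint operators
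\[\Lambda\xi=\Lambda_{Y,Y'}\xi=\E\,Y_i^*\xi Y_i',\qquad L\xi=L_{Y,Y'}\xi=a\xi+\xi a'-2\Lambda\xi.\]
We write $\Lambda_Y$ and $L_Y$ when $Y'=Y$. Expanding the square gives
\begin{equation}\label{eq:L}
\la\xi,L\xi\ra=\E\,\lambda_i^{1/2}\big\|Y_i\xi-\lambda_i^{-1/2}\xi Y_i'\big\|^2.
\end{equation}
By Cauchy-Schwarz, $\|\Lambda_Y\|\leq\|a\|$. On $L^2(\M)$ we have $\Lambda_Y(x\Omega)=\Phi_Y(x)\Omega$.

\section{Technical analysis}\label{sec:tech}
The results needed later are Proposition \ref{prop:core}, which constructs the core, Lemma \ref{lem:motion}, which linearizes its equation, and Proposition \ref{prop:outlier}, together with the bimodule lemmas that precede it. We begin with an inequality for Connes fusion.

\begin{lem}\label{lem:fusion}
Let $\eta$ be a unit vector in an $\M_1$-$\M_2$ bimodule $\cK$. Write $\eta=v|\eta|$, where $v:L^2(\M_2)\to\cK$ is a right $\M_2$-linear partial isometry, and put $\zeta=v|\eta|v^*\in\cK\otimes_{\M_2}\overline{\cK}$. Both states of $\zeta$ equal the left state of $\eta$, and
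\begin{align}
\la\eta,\Lambda_{Y,Y'}\eta\ra^2&\leq\la\zeta,\Lambda_Y\zeta\ra\,\la|\eta|,\Lambda_{Y'}|\eta|\ra,\label{eq:fus1}\\
\la\zeta,L_Y\zeta\ra+\la|\eta|,L_{Y'}|\eta|\ra&\leq2\la\eta,L_{Y,Y'}\eta\ra.\label{eq:fus2}
\end{align}
\end{lem}
\begin{proof}
The fusion $\cK\otimes_{\M_2}\overline\cK$ is the standard form of the commutant of the right action, and $\zeta$ is the positive vector implementing the vector state of $\eta$. This gives the first claim. The form $s(x,y)=\la x|\eta|,|\eta|y\ra$ on $\M_2$ is positive semidefinite. With $x_i=v^*Y_iv\in\M_2$, the three inner products in \eqref{eq:fus1} are $\E s(x_i,Y_i')$, $\E s(x_i,x_i)$ and $\E s(Y_i',Y_i')$. So \eqref{eq:fus1} is Cauchy-Schwarz, and \eqref{eq:fus2} follows by the inequality of arithmetic and geometric means.
\end{proof}

The equation of the core contains an auxiliary parameter $\alpha$. This lets us solve the same equation for two nearby values of $q$.

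\begin{prop}\label{prop:core}
There are $\theta>0$ and $n_1$ such that, if $\kappa\leq|\alpha|\leq1-\kappa$, $|q-\alpha|\leq\theta$ and $n\geq n_1$, then every frame determines a tuple $Y$, its \emph{$\alpha$-core}, with the following properties.
\begin{enumerate}
\item The vectors $\lambda_i^{1/4}Y_i\Omega$ are orthonormal, and $\|\sum v_i(Y_i-X_i)\|\leq C\varepsilon\|v\|$ for $v\in\C^I$. The linear map $e_i\mapsto\lambda_i^{1/4}Y_i\Omega$ is independent of the frame and commutes with second quantizations.
\item There is a scalar matrix $\mu$ with $\|\mu\|\leq C(\varepsilon+|q-\alpha|)$ such that
\[S_j(Y):=\Phi_Y(Y_j)-\frac\alpha2(aY_j+Y_ja)=\sum_kY_k\mu_{kj}.\]
\item In operator norm, $a=1+O(\varepsilon)$; $\Phi_Y(y)=qy+O(\varepsilon\|v\|)$ for $y=\sum v_iY_i$; and $\Phi_Y(Y_i^*Y_k)=q^2Y_i^*Y_k+O(\varepsilon)$ for $i\neq k$.
\item $\Lambda_Y=O(\varepsilon)$ on the coarse bimodule, and $\Lambda_Y=Q+O(\varepsilon)$ on $L^2(\M)$. More generally, if $Y'$ is the core of another frame $(e_i')$, then $\Lambda_{Y,Y'}=\E\la e_i,e_i'\ra Q+O(\varepsilon)$ on $L^2(\M)$.
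\item For fixed $\alpha$ and fixed weights, $\chi=\E\,\varphi(Y^j\Phi_Y(Y_j))$ is an injective function of $q$.
\end{enumerate}
\end{prop}
\begin{proof}
As in \cite{GS}, we solve the equation in a weighted tensor algebra. Let $\mathcal B$ be the completion of the tensor algebra of $\h_0$ for the norm $\sum_k\rho^k\|x_k\|_0$, where $\|\cdot\|_0$ is the undeformed tensor norm. Take $\theta\leq\kappa/4$. For complex $z$ with $|z-\alpha|<2\theta$, define a product on $\mathcal B$ by the pairing formula, with $z$ in place of $q$.

The terms with $j$ pairs lower the degree by $2j$ and have total norm at most $(R^{1/2}(1-|z|)^{-3})^j$. So for a large $\rho=\rho(\kappa,R)$ the product is bounded and holomorphic in $z$. For $z=q$, the Wick formula gives $\|W(x_k)\|\leq C^k\|x_k\|_0$. Enlarging $\rho$, we may regard $\mathcal B$ as a subalgebra of $\M$ with bounded inclusion.

For $d\in\mathcal B^I$, view the part of degree $k$ as a linear map $d^{(k)}:\C^I\to\h_0^{\otimes k}$, and put
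\[|d|_\infty=\sum_k\rho^k\|d^{(k)}\|,\qquad|d|_2=n^{-1/2}\sum_k\rho^k\|d^{(k)}\|_{HS},\qquad\|d\|=|d|_\infty+\varepsilon^{-1}|d|_2.\]
All estimates below are made degree by degree, so they apply to these norms.

Left multiplication by $X_i$ is $\lambda_i^{-1/4}\ell_i+\lambda_i^{1/4}\ell^\dagger_{\bar i}$, where $\ell_ix=e_i\otimes x$ and $\ell_i^\dagger$ is $z$-annihilation. The $\ell_i$ have orthogonal ranges, $\sum_i\|\ell_i^\dagger x\|_0^2\leq C\|x\|_0^2$, and $\ell_i^\dagger\ell_j-z\ell_j\ell_i^\dagger=\delta_{ij}$. Right multiplication has a similar form. After moving annihilators to the right of creators, we obtain
\begin{equation}\label{eq:Phi}
\Phi_X=z^N+O(\varepsilon^2)\quad\text{on }\mathcal B.
\end{equation}
We also claim that the two families indexed by $j$,
\begin{equation}\label{eq:comm}
\E_i(X^iX_j-zX_jX^i)d_i\qquad\text{and}\qquad\E_i\,d^i(X_jX_i-zX_iX_j),
\end{equation}
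have norm at most $C\varepsilon\|d\|$. In the first, the terms $\ell_j\ell_i^\dagger$ cancel. Each remaining term contains $\delta_{ij}$, or $\ell_{\bar i}$, or $\ell_{\bar j}^\dagger$. In each case averaging gains a factor $n^{-1/2}$ in $|\cdot|_2$. So the family has $|\cdot|_2\leq C\varepsilon^2|d|_2$, and trivially $|\cdot|_\infty\leq C|d|_2$. The second family is treated symmetrically.

We look for $B\in\mathcal B^I$ with components of odd degree at least $3$ and with $\Delta B_j=\lambda_jB_j$. Put
\[G_{jk}=\delta_{jk}+\varphi(B^jB_k),\qquad Y=(X+B)G^{-1/2},\qquad\beta=\E(B^iX_i-X^iB_i),\]
where $\varphi$ is the part of degree $0$. Let $\widetilde S_j=S_j(Y)-\frac\alpha2[\beta,Y_j]$, and write the part of $\widetilde S$ of degree one as $X\mu'$ with $\mu'$ a scalar matrix. We first solve
\[F(B):=\widetilde S-(X+B)\mu'=0.\]
By \eqref{eq:Phi}, $\|F(0)\|\leq C\varepsilon$. Put $y=\E B^iX_i$ and $y'=\E X^iB_i$. By \eqref{eq:Phi} and \eqref{eq:comm}, up to $O(\varepsilon\|B\|)$ the part of $S_j(Y)$ linear in $B$ is
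\[(z^N-\alpha)B_j+z(yX_j+X_jy')-\frac\alpha2\big((y+y')X_j+X_j(y+y')\big).\]
Up to $O(\theta\|B\|)$ this equals $(z^N-\alpha)B_j+\frac\alpha2[\beta,X_j]$.

For $\|B\|$ small, the terms of higher order have both $|\cdot|_2$ and $|\cdot|_\infty$ at most $C|B|_2|B|_\infty$, and so are $O(\|B\|^2)$. Hence $F(B)-(z^N-z)B$ has Lipschitz constant $O(\varepsilon+\theta)$ on balls of radius $O(\varepsilon)$. The operator $z^N-z$ has a bounded inverse in degrees at least $3$. For small $\theta$ and large $n$, the contraction principle gives a solution with $\|B\|\leq C\varepsilon$, holomorphic in $z$. The iteration is covariant under changes of frame. For $z=q$ it preserves the condition $B_j^*=B_{\bar j}$. So $Y$ is a tuple satisfying (1), and $\beta=-\beta^*$ lies in the centralizer of $\varphi$.

We now remove $\beta$. On $L^2(\M)$ consider the self-adjoint operator $S$ and the skew-adjoint operator $b$ given by
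\begin{equation}\label{eq:S}
S\xi=\Lambda_Y\xi-\frac\alpha2(a\xi+\xi a),\qquad b\xi=\frac\alpha2(\beta\xi-\xi\beta).
\end{equation}
Let $\Pi$ be the projection onto the span of the $Y_j\Omega$. We have shown that $(1-\Pi)S\Pi=(1-\Pi)b\Pi$. Put $S^j(Y)=\lambda_j^{1/2}S_{\bar j}(Y)$. Direct expansion gives $\E\,Y^jS_j(Y)=\E\,S^j(Y)Y_j$. By the KMS condition,
\[\Tr(\Pi b^*S\Pi)=\frac\alpha2\sum_j\varphi\big(\beta^*(S^j(Y)Y_j-Y^jS_j(Y))\big)=0.\]
Therefore $\|(1-\Pi)b\Pi\|_{HS}^2=-\Tr(\Pi b^*\Pi S\Pi)$. The right side is purely imaginary, so both sides vanish and $(1-\Pi)S\Pi=0$. This is the equation in (2). The bound on $\mu$ and part (3) follow from \eqref{eq:Phi} and $|Y-X|_\infty\leq C\varepsilon$.

For (4), replace the cores by $X$ and $X'$ and expand using \eqref{eq:rel}. The commutators $[c^*(e_i),r(e_i')]$ give the multiple of $Q$; they are absent on the coarse bimodule. All other terms are $O(n^{-1/2})$ by \eqref{eq:row}. For (5), $\chi$ extends holomorphically to $|z-\alpha|<2\theta$, where it equals $z+O(\varepsilon)$. By Cauchy's estimate, $\chi'=1+O(\varepsilon)$ on $[\alpha-\theta,\alpha+\theta]$.
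\end{proof}

From now on $n$ is large. By (4), on $L^2(\M)$ the operator $L_Y=2(1-Q)+O(\varepsilon)$ has kernel $\C\Omega$, and the rest of its spectrum lies in $[\kappa,\infty)$.

\begin{lem}\label{lem:motion}
Let $Y$ and $Y'$ be $\alpha$-cores with the same weights in $\M_1=\Gamma_q(\hr,U_t)$ and $\M_2=\Gamma_p(\kr,V_t)$. Let $\varphi,\psi$ be the vacuum states, and let $\xi$ be a unit vector in an $\M_1$-$\M_2$ bimodule. Put $\delta^2=\la\xi,L\xi\ra$ and $d_j=Y_j\xi-\lambda_j^{-1/2}\xi Y_j'$.
\begin{enumerate}
\item The left and right states of $\xi$ are within $C\delta$ of $\varphi$ and $\psi$.
\item If $L\xi=\delta^2\xi$ and $\delta$ is small enough, then in mean
\[(\Lambda-q)d_j=O(\sigma\delta),\qquad\text{where }\sigma=\varepsilon^{1/2}+|q-\alpha|+|p-\alpha|+\delta.\]
\item Suppose that for each $\lambda$ the matrix $(\la Y_k\xi,\xi Y_j'\ra)_{\lambda_k=\lambda_j=\lambda}$ is Hermitian. Let $\delta_\infty=\sup_{\|v\|=1}\|\sum v_jd_j\|$. Then
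\[\E_j\sum_{k:\lambda_k=\lambda_j}|\la Y_k\xi,d_j\ra|^2\leq C(\varepsilon+\delta_\infty)^2\delta^2.\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:fus2} and the spectral gap of $L_{Y'}$, we have $\||\xi|-\Omega_\psi\|\leq C\delta$. For the left state, use the conjugate bimodule.

(2) Let $T_{ji}=Y^iY_j-qY_jY^i$. Then
\[\E_j\lambda_j^{1/2}T_{ji}^*T_{jk}=\Phi_Y(Y^{i*}Y^k)-q\Phi_Y(Y^{i*})Y^k-qY^{i*}\Phi_Y(Y^k)+q^2Y^{i*}aY^k,\]
which is $O(\varepsilon)$ for $i\neq k$ by Proposition \ref{prop:core}(3). Hence, for any vectors $\xi_i$,
\begin{equation}\label{eq:T}
\E_j\|\E_iT_{ji}\xi_i\|^2\leq C\varepsilon\,\E\|\xi_i\|^2.
\end{equation}
There is a mirror estimate for right multiplication by $Y_j'Y_i'-pY_i'Y_j'$.

For $y\in\M_2$ with $\sigma_s^\psi(y)=\lambda^{is}y$, write $\eta\circ y=\lambda^{-1/2}\eta y$. The map $\partial P=P(Y)\xi-\xi\circ P(Y')$ on polynomials satisfies the Leibniz rule, and $\partial Y_j=d_j$. Put
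\[y=\E\,\partial(Y^i)\circ Y_i'=\Lambda\xi-\xi a',\qquad y'=\E\,Y^id_i=a\xi-\Lambda\xi.\]
These vectors are $O(\delta)$, and $y'-y=\delta^2\xi$ and $y+y'=\partial a$. By \eqref{eq:T} and its mirror image, in mean
\begin{align*}
\partial(\Phi_Y(Y_j))&=\Lambda d_j+\E_i\,\partial(Y^i)\circ Y_j'Y_i'+\E_iY^iY_jd_i\\
&=\Lambda d_j+p\,y\circ Y_j'+qY_jy'+O(\varepsilon^{1/2}\delta),\\
\tfrac12\partial(aY_j+Y_ja)&=d_j+y\circ Y_j'+Y_jy'+O(\varepsilon\delta+\delta^2).
\end{align*}
So $\partial S_j=(\Lambda-q)d_j+O(\sigma\delta)$. On the other hand, if $\mu$ and $\mu'$ are the matrices of the two cores,
\[\partial S_j=\sum_kd_k\mu'_{kj}+x_j\xi,\qquad x_j=\sum_kY_k(\mu-\mu')_{kj}.\]
The first sum is $O(\sigma\delta)$ in mean. Thus $(\Lambda-q)d_j=x_j\xi+O(\sigma\delta)$.

For $x=\sum v_kY_k$ we have $\|x\xi\|\geq\|v\|/C$ by (1), and
\[\Lambda(x\xi)=\Phi_Y(x)\xi-\E\,Y^ixd_i=qx\xi+O(\sigma\|v\|).\]
Pairing the previous equation with $x_j\xi$ now shows that $x_j\xi=O(\sigma\delta)$ in mean.

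(3) Let $\omega,\omega'$ be the two states of $\xi$. For $\lambda_k=\lambda_j=\lambda$, the hypothesis and Proposition \ref{prop:core}(1) give
\[2\la Y_k\xi,d_j\ra=\la d_k,d_j\ra+(\omega-\varphi)(Y_k^*Y_j)-\lambda^{-1}(\omega'-\psi)(Y_j'Y_k'^*).\]
The first matrix on the right has Hilbert-Schmidt norm at most $C\delta_\infty\delta\sqrt n$. Now let $\|w\|_{HS}=1$. The operator $\sum w_{kj}X_k^*X_j$ is within $C$ of a scalar, so $\sum w_{kj}Y_k^*Y_j$ is within $C\varepsilon\sqrt n$ of a scalar. By (1), the second matrix has Hilbert-Schmidt norm at most $C\varepsilon\delta\sqrt n$. The same holds for the third.
\end{proof}

We turn to the bimodules attached to a description $\M=\Gamma_p(\kr,V_t)$, where $|p|\leq1-\kappa$. Let $\K$ be the one-particle space and $\F=\F_p(\K)$. Related decompositions and fusion rules appear in \cite{Avs, DT}.

A \emph{Fock bimodule} is a Hilbert space graded by the non-negative integers, with operators $c(e),r(e)$ of degree one, linear in $e\in\K$, and a diagonalizable self-adjoint operator $D$ of degree zero. We require \eqref{eq:rel} with $(p,D)$ in place of $(q,Q)$. By induction on the degree, the space is generated under the $c(e)$ by the joint kernel of the $c^*(e)$. So it is a multiple of the Fock representation, and likewise on the right. The usual formulas therefore define commuting normal left and right actions of $\M$.

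A \emph{root} is a vector killed by all $c^*(e)$ and $r^*(e)$. The roots generate the space. By \eqref{eq:rel}, a unit root $f$ with $Df=tf$ generates a bimodule $\cH_t$ depending only on $t$, and orthogonal such roots generate orthogonal bimodules. The bimodule $\cH_0$ is coarse. Exchanging $c(e)$ with $r(Je)$ defines a conjugation $J$ on $\cH_t$ with $J(x\xi y)=y^*(J\xi)x^*$. We use two models.

First, for $|t|\leq1$, let $\cK_t=\F_p(\K\oplus\K)$ with the operators $c(e\oplus0)$, $r(te\oplus\sqrt{1-t^2}e)$ and $D=tp^N$. Its vacuum generates $\cH_t$, which contains $\F=L^2(\M)$. In this model we see that
\begin{equation}\label{eq:coef}
\la xf,fy\ra_{\cH_t}=\la t^Nx\Omega_\psi,\Omega_\psi y\ra\qquad(x,y\in\M).
\end{equation}
Also $\cK_1\ominus L^2(\M)$ is a direct sum of copies of the $\cH_{p^l}$, $l\geq1$.

Second, for $|t|<1$, add two letters $f,f'$ to $\K$ and form the mixed Fock space of \cite{BS}. A crossing of two letters of $\K$ has weight $p$, a crossing of a letter of $\K$ with a new letter has weight $t$, and the other crossings have weight $0$. With $u,v,w$ ranging over words in $\K$, the words $ufv$ span $\cH_t$. The words $ufvf'w$ span a Fock bimodule $\cH_{t,t}$. The latter is the sum of $\cH_{t^2}$, spanned by the words $uff'w$, and of copies of the $\cH_{t^2p^l}$, $l\geq1$.

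\begin{lem}\label{lem:tt}
$\cH_t\otimes_\M\overline{\cH_t}\cong\cH_{t,t}$, and the canonical conjugation restricts to $J$ on $\cH_{t^2}$.
\end{lem}
\begin{proof}
Identify $\overline{\cH_t}$ with $\cH_t$ by $J$, using the letter $f'$ in this copy. Let $\mathcal R$ and $\mathcal L$ be the joint kernels of the $r^*(e)$ and of the $c^*(e)$. Concatenation identifies $\cH_t$ with $\mathcal R\otimes\F$ as a right module and with $\F\otimes\mathcal L$ as a left module. So the fusion is $\mathcal R\otimes\F\otimes\mathcal L$, and we map it to $\cH_{t,t}$ by concatenation.

For $k\in\mathcal L$, the map $\xi\mapsto\xi k$ commutes with left creation and annihilation of letters in $\K\oplus\C f$. Hence our map is a left $\M$-linear isometry. It is clearly onto, and it is right $\M$-linear by symmetry. The conjugation becomes reversal of words.
\end{proof}

The intertwiner in the next lemma moves the letter $f$ along a word. It is modelled on the construction of Pytlik and Szwarc \cite{PS} for free groups.

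\begin{lem}\label{lem:small}
For $|t|$ small enough there is a right $\M$-linear unitary $T:\cH_t\to\F\otimes\F$ with the following properties. Here $T'$ is its left $\M$-linear mirror image.
\begin{enumerate}
\item The map $u\otimes v\mapsto T(ufv)$ is $1+O(|t|)$, and $\|T-T'\|\leq C|t|$.
\item $T\otimes_\M T':\cH_{t,t}\to\F\otimes\F\otimes\F$ maps unit vectors of $\cH_{t^2}$ to within $C|t|$ of $\F\otimes\Omega_\psi\otimes\F$.
\end{enumerate}
Consequently, if $Y\subset\M$ is a core coming from any description of $\M$, then for all $|t|\leq1$
\begin{equation}\label{eq:linear}
\|\Lambda_Y\|_{\cH_t}\leq C(|t|+\varepsilon).
\end{equation}
\end{lem}
\begin{proof}
Let $m$ denote concatenation, and let $m_j$ be its restriction to $\F\otimes\K^{\otimes_p^j}$. Put
\[\Xi(ufv)=\sum_{j\geq0}t^j(1\otimes m)(m_j^*u\otimes v).\]
As a function of $u\otimes v$ this is $1+O(|t|)$, and it commutes with the $r(e)$. It commutes with the $r^*(e)$ as well, because
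\[r^*(e)(ufv)=uf\,r^*(e)v+tp^{|v|}(r^*(e)u)fv,\qquad(1\otimes r^*(e))m_j^*=m_{j-1}^*r^*(e).\]
So $\Xi$ maps $\mathcal R$ onto $\F\otimes\Omega_\psi$ degree by degree, and $\la\xi,\xi'\ra=\la\Xi\xi,(G\otimes1)\Xi\xi'\ra$ for a positive graded operator $G$. Since $\|uf\|=\|u\|$, we get
\[1=\sum_{j\geq0}t^{2j}m_j(G\otimes1)m_j^*.\]
The term $j=0$ is $G$. So $G\leq1$, and then $1-G\leq Ct^2$. Thus $T=(G^{1/2}\otimes1)\Xi$ satisfies (1).

For $\xi,\xi'$ in the two copies of $\cH_t$ we have $(T\otimes_\M T')(\xi\xi')=(1\otimes m\otimes1)(T\xi\otimes T'\xi')$, as one checks for $\xi\in\mathcal R\F$ and $\xi'\in\F\mathcal L$. On the words $uff'w$ this is a power series in $t$ with uniformly bounded operator coefficients, whose first term takes values in $\F\otimes\Omega_\psi\otimes\F$. With (1) for $t^2$, this gives (2).

Finally, $\la Y_i\xi,\xi Y_i\ra=\la T'^*Y_iT'\xi,T^*((T\xi)Y_i)\ra$. So \eqref{eq:linear} follows from (1) and Proposition \ref{prop:core}(4). For $|t|$ not small it is trivial.
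\end{proof}

\begin{prop}\label{prop:outlier}
Suppose that $\M=\Gamma_q(\hr,U_t)=\Gamma_p(\kr,V_t)$, where $\kappa\leq|q|\leq1-\kappa$, $|p|\leq1-\kappa$ and $n=n_R(U)$ is large. Let $Y$ be a $q$-core of the first description, and form the $\cH_t$ from the second. Then
\[\sup_{l\geq1}\|\Lambda_Y\|_{\cH_{p^l}}\geq|q|-C\varepsilon^{1/2}.\]
\end{prop}
\begin{proof}
Assume that the supremum is at most $|q|-\tau$, where $0<\tau\leq|q|/2$. We show that $\tau\leq C\varepsilon^{1/2}$. Let $\cK$ be the Hilbert space ultraproduct of the $\cK_t$ along a sequence $t\uparrow1$. It carries commuting actions of $\M$, not necessarily normal, and the constant sequences form a copy of the bimodule $\cK_1$.

We first claim that $\|\Lambda\|\leq C\varepsilon^{1/2}$ on $\cK\ominus\cK_1$. For the binormal part we use Ozawa's argument \cite{Oza}. The operator $p^N$ is compact, so the $c(e)$ and the $r(e)$ generate commuting $C^*$-algebras on $\cK\ominus\cK_1$. By (K) and (BO), the binormal part is weakly contained in the coarse bimodule, and there $\Lambda=O(\varepsilon)$.

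Now let $(\eta_t)$ be a unit vector whose right state is singular. The weak limit of $|\eta_t|$ defines a normal functional dominated by that state, so it is zero. As $Q$ is compact, \eqref{eq:fus1} gives $\lim\la\eta_t,\Lambda\eta_t\ra^2\leq C\varepsilon$. Singular left states are treated symmetrically, and the claim follows.

Thus $\|\Lambda\|\leq|q|-\tau$ on $\cK\ominus L^2(\M)$. So $L$ has kernel $\C\Omega_\varphi$ on $\cK$, and no other spectrum below $\kappa$. Hence, along the ultrafilter, $L$ has on $\cK_t$ a simple lowest eigenvalue $\delta_t^2\to0$. Its unit eigenvector $\xi_t$ tends to a multiple of $\Omega_\varphi$. It lies in $\cH_t$, because $\Omega_\varphi$ does, and we may take $J\xi_t=\xi_t$.

We have $\delta_t>0$. Indeed, suppose that $0$ is in the spectrum of $L$ on $\cH_t$, where $|t|<1$. By \eqref{eq:fus2} the same holds on $\cH_{t,t}$. By \eqref{eq:linear}, $L\geq1$ on $\cH_{t'}$ when $|t'|$ is small. So $0$ is in the spectrum on some $\cH_{t'}$ with $|t'|\leq t^2$. Iterating gives a contradiction.

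Let $u_s=[D\varphi:D\psi]_s$, and let $\Delta^{is}$ be the modular group of $\F_p(\K\oplus\K)$. The unitary group $\xi\mapsto u_s(\Delta^{is}\xi)u_s^*$ on $\cK_t$ implements $\sigma^\varphi$ on both sides. It commutes with $L$, and with $J$ on $\cH_t$, so it fixes $\xi_t$. As $t\to1$ it converges strongly, and its limit restricts to $\Delta_\varphi^{is}$ on $L^2(\M)$.

Apply Lemma \ref{lem:motion} to $\xi_t$, with $Y'=Y$. The hypothesis of part (3) holds because $J\xi_t=\xi_t$, and $\delta_\infty\to0$ because $n$ is fixed. The vectors $\hat d_j=(d_j/\delta_t)_t\in\cK$ satisfy $\E\|\hat d_j\|^2\geq R^{-1/2}$ by \eqref{eq:L}, and $(\Lambda-q)\hat d_j=O(\varepsilon^{1/2})$ in mean. So their components in $\cK\ominus L^2(\M)$ are $O(\varepsilon^{1/2}/\tau)$ in mean.

The component of $\hat d_j$ in $L^2(\M)$ is a $\lambda_j$-eigenvector of $\Delta_\varphi$. Since $\Lambda=Q+O(\varepsilon)$ there, it lies within $O(\varepsilon^{1/2})$ of $\h_{\lambda_j}$ in mean, and hence of the span of the $Y_k\Omega_\varphi$ with $\lambda_k=\lambda_j$. By Lemma \ref{lem:motion}(3) it is $O(\varepsilon^{1/2})$ in mean. Altogether $1\leq C\varepsilon^{1/2}/\tau$.
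\end{proof}

\section{Main result}\label{sec:main}
Both theorems follow from the uniqueness of the core.

\begin{prop}\label{prop:unique}
There is $n_0$ such that the following holds under the hypotheses of Theorem \ref{thm:main}. Suppose that $\M=\Gamma_q(\hr,U_t)=\Gamma_p(\kr,V_t)$, and let $Y$ be a $q$-core of the first description. Then $|p-q|\leq\theta$, and there are a $q$-core $Y'$ of the second description, with the same weights, and a unitary $u\in\M$ such that $\psi=\varphi\circ\Ad u$ and $Y_i=uY_i'u^*$ for all $i$.
\end{prop}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $n\to\infty$. We suppress its index and pass to subsequences freely; $o(1)$ refers to this sequence. We may assume that $q\to q_\infty$ and $p\to p_\infty$. Let $P_k$ be the projection onto the tensors of degree $k$ in $\F=\F_p(\K)$, and put $Q'=\sum p^kP_k$.

\medskip\noindent\emph{Step 1: the fusion inequality is saturated.}
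We may assume that $\gamma_l=\lim\|\Lambda_Y\|_{\cH_{p^l}}$ exists for all $l\geq1$. By \eqref{eq:linear}, limits commute with suprema over $l$, and $\gamma_l\leq C|p_\infty|^l$. Proposition \ref{prop:outlier} gives $\sup_l\gamma_l\geq|q_\infty|$, so $p_\infty\neq0$.

Let $s=\sup_l\gamma_l|p_\infty|^{-l}<\infty$. By \eqref{eq:fus1} and Lemma \ref{lem:tt},
\[\gamma_l^2\leq\sup_{k\geq2l}\gamma_k\leq s|p_\infty|^{2l}.\]
Thus $s^2\leq s$, that is, $\gamma_l\leq|p_\infty|^l$. Since $|p|\leq|q|$, we conclude that $\gamma_1=|p_\infty|=|q_\infty|$.

Suppose that $t=p^l$ and that $\eta\in\cH_t$ is a unit vector with $|\la\eta,\Lambda_Y\eta\ra|=|t|+o(1)$. Then both factors on the right of \eqref{eq:fus1} are asymptotically maximal. For the second factor this means that $|\eta|=\Omega_\varphi+o(1)$. For the first, it means that $\la\zeta,\Lambda_Y\zeta\ra=t^2+o(1)$ and that $\zeta$ is within $o(1)$ of $\cH_{t^2}$, because $\|\Lambda_Y\|\leq t^2|p|+o(1)$ on $\cH_{t,t}\ominus\cH_{t^2}$.

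By induction, for every fixed $j\geq1$ and $t=p^{2^j}$ there are unit vectors $\eta=J\eta\in\cH_t$ with $\la\eta,\Lambda_Y\eta\ra=t+o(1)$. The conclusions of the last paragraph apply to them. We may take them to be finite sums of words.

\medskip\noindent\emph{Step 2: the core has degree one, up to matrix coefficients.}
Fix a large $j$. The vector $T\eta$ lies in $\C^d\otimes L^2(\M)$ for a finite-dimensional subspace $\C^d\subset\F$. Write $T\eta=\bv|\eta|$, where $\bv$ is a column over $\M$. After increasing $d$ by one, we may assume that $\bv^*\bv=1$.

We have $(T\otimes_\M T')\zeta=\bv|\eta|\bv^*=T(\eta\bv^*)$. By Lemma \ref{lem:small}(2), the entries of the row $T(\eta\bv^*)$ lie in $\F\otimes\Omega_\psi$, up to a total error $O(t)$. Since $T=T'+O(t)$ and $T'$ is left linear, the same is true for the matrix $T(\bv\eta\bv^*)$. Since $J\eta=\eta$, its entries also lie in $\Omega_\psi\otimes\F$, up to $O(t)$. Hence
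\[\bv\eta\bv^*=b\otimes f+O(t)\]
for a Hermitian scalar matrix $b$ with $\Tr b^2=1$.

Put $\tO=|b|\otimes\Omega_\psi\in L^2(M_d(\M))$. Comparing right states and using the Powers-St\o rmer inequality, we get $\bv\Omega_\varphi\bv^*=\tO+O(t^{1/2})$. Put $Z_i=\bv Y_i\bv^*$. On $d\times d$ matrices over any bimodule, $\Lambda_Z$ is unitarily equivalent to $\Lambda_Y\oplus0$. Over $\cH_t$ it has norm at most $t+o(1)$, so \eqref{eq:coef} gives
\[t-O(t^2)\leq\la b\otimes f,\Lambda_Z(b\otimes f)\ra=\sum_kt^k\beta_k,\qquad\beta_k=\E\la P_kZ_i(b\otimes\Omega_\psi),(b\otimes\Omega_\psi)Z_i\ra.\]
Here $\beta_0=O(\varepsilon)$, because it is a coefficient of $\Lambda_Z$ over $\cH_0$. By Cauchy-Schwarz, $|\beta_k|\leq w_k:=\E\lambda_i^{1/2}\|P_kZ_i\tO\|^2$, and $\sum_kw_k\leq\|a\|$. Therefore $w_1\geq1-O(t)$ and $\sum_{k\neq1}w_k=O(t)$.

Letting $j\to\infty$ slowly, we obtain $\bv$ and $b$ such that
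\begin{equation}\label{eq:deg1}
\bv\Omega_\varphi\bv^*=\tO+o(1),\qquad\E\|(1-P_1)Z_i\tO\|^2\to0.
\end{equation}

\medskip\noindent\emph{Step 3: the coefficients are scalars.}
Call a bounded sequence $\xi$ in $L^2(M_d(\M))\otimes\ell^2$ \emph{tame} if
\[\|y\xi\|\leq C\|y\tO\|+o(1)\quad\text{and}\quad\|\xi y\|\leq C\|\tO y\|+o(1),\]
uniformly over contractions $y\in M_d(\M)$. The vectors $Z_i\tO=\lambda_i^{-1/2}\tO Z_i+o(1)$ are tame, uniformly in $i$.

Let $z_i=\sum_eb_{ie}\otimes W(e)$ be the part of $Z_i$ of degree one, where $e$ runs over an orthonormal basis of $\K$. Then $z_i=c_i+c_{\bar i}^*$ with $c_i=\sum_eb_{ie}\otimes c(e)$. These operators are uniformly bounded, since $\sum_eb_{ie}^*b_{ie}\leq\|Z_i\|^2$. By \eqref{eq:deg1}, $\Lambda_Z=\Lambda_z+o(1)$ on tame vectors.

Put $g_{ki}=\sum_eb_{ke}^*b_{ie}$. In mean over $k$ and $i$,
\[g_{ki}\tO=P_0z_k^*z_i\tO=P_0Z_k^*Z_i\tO+o(1)=(\lambda_k/\lambda_i)^{1/2}P_0(\tO Z_k^*Z_i)+o(1).\]
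So $\E\|g_{ki}\tO\|^2$ is at most $C$ times a coefficient of $\Lambda_Z^2$ over $\cH_0$, plus $o(1)$. It therefore tends to $0$. If $\xi$ is tame and the $T_i$ are uniformly bounded operators commuting with the left action of $M_d$, then \eqref{eq:row} gives
\[\|\E\,c_iT_i\xi\|^2\leq C\,\E_{k,i}\la T_k\xi,T_ig_{ki}\xi\ra\to0.\]

Now let $z'$ be any bounded family of degree one with $z_i'^*=z'_{\bar i}$. Write right multiplication by $z_i'$ as $r_i+r_{\bar i}^*$, where $r_i$ is its creation part. In the expansion of $\E\la z_i\xi,\xi z_i'\ra$, the last estimate disposes of everything except the commutators $[r_i^*,c_i]$. Thus, for tame $\xi$,
\begin{equation}\label{eq:wick}
\la\xi,\Lambda_{z,z'}\xi\ra=\la\xi,(\Gamma\otimes Q')\xi\ra+o(1),
\end{equation}
where $\Gamma$ is the compression of $\Lambda_{z,z'}$ to $M_d\otimes\Omega_\psi$.

Take $z'=z$, and apply \eqref{eq:wick} both to $Z_j\tO$ and to
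\[\xi_j=\sum_e(b_{je}|b|\otimes\Omega_\psi)\otimes e\in L^2(M_d(\M))\otimes\K.\]
The $\xi_j$ are tame, because their states on $M_d$ are dominated by those of $Z_j\tO$. Since $\Lambda_Z(Z_j\tO)=qZ_j\tO+o(1)$, we get
\[p\,\E\la\xi_j,(\Lambda_Z\otimes1)\xi_j\ra=q\,\E\|\xi_j\|^2+o(1).\]
Up to $o(1)$, the operator $\Lambda_Z$ fixes $\tO$ and has norm at most $1-\kappa$ on its orthogonal complement. As $|p/q|\to1$, it follows that $p-q\to0$ and that $\xi_j$ is within $o(1)$ of $\tO\otimes\K$ in mean. In other words,
\[Z_j\tO=(1\otimes y_j)\tO+o(1)\ \text{ in mean},\qquad y_j=(\Tr(b^2\,\cdot)\otimes\mathrm{id})(z_j)\in W(\K).\]

Let $u\in M_d$ be a unitary commuting with $|b|$. The vector $u\tO$ is tame, so
\[\la u\tO,\Lambda_Z(u\tO)\ra=\la\tO,\Lambda_{1\otimes y}\tO\ra+o(1)\to1.\]
Hence $|\Tr(ub^2)|\to1$. Choosing for $u$ a suitable diagonal matrix of signs, we see that the largest eigenvalue of $b^2$ tends to $1$.

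Diagonalize $b$, and let $v$ be the entry of $\bv$ corresponding to this eigenvalue. Then $v\Omega_\varphi v^*=\Omega_\psi+o(1)$, and $vY_i\Omega_\varphi v^*=y_i\Omega_\psi+o(1)$ in mean. By (D) there is a unitary $w$ with $(w-v)\Omega_\varphi\to0$, and both relations hold with $w$ in place of $v$. We conjugate the first description of $\M$ by $w$. Writing $\Omega=\Omega_\psi$, we have arranged that
\[\Omega_\varphi=\Omega+o(1),\qquad Y_i\Omega=y_i\Omega+o(1)\ \text{ in mean}.\]
From now on $d=1$. Then \eqref{eq:wick} says that, for tame $\xi$,
\begin{equation}\label{eq:wick1}
\la\xi,\Lambda_{Y,z'}\xi\ra=\gamma\la\xi,Q'\xi\ra+o(1),\qquad\gamma=\E\la y_i\Omega,\Omega z_i'\ra\in\R.
\end{equation}
Taking $z'=y$ gives $\la\xi,Q\xi\ra=\la\xi,Q'\xi\ra+o(1)$.

\medskip\noindent\emph{Step 4: the weights agree.}
Let $u_s=[D\varphi:D\psi]_s$, so that $\Delta_{\varphi,\psi}^{is}=u_s\Delta_\psi^{is}$. The states of $u_s\Omega$ are $\psi\circ\sigma_{-s}^\varphi$ and $\psi$, so these vectors are tame, uniformly in $s$. For $z_i'=\lambda_i^{-is}\sigma_s^\psi(y_i)$ we have
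\[\la u_s\Omega,\Lambda_{Y,z'}(u_s\Omega)\ra=\la\Omega,\Lambda_{Y,y}\Omega\ra\to1,\]
and $|\gamma|\leq1+o(1)$ in \eqref{eq:wick1}. So $u_s\Omega$ is within $o(1)$ of $\C\Omega$, uniformly in $s$. It follows that $\Delta_\varphi^{is}=\Delta_\psi^{is}+o(1)$ on tame vectors, uniformly in $s$.

Let $R^{-1}\leq\lambda\leq R$, and let $\eta\in\K_\lambda$ be a unit vector. It is tame and almost orthogonal to $\Omega_\varphi$, and $\la\eta,Q\eta\ra=q+o(1)$. Since $q$ is an isolated extreme point of the spectrum of $Q$ on $\Omega_\varphi^\perp$, the vector $\eta$ is within $o(1)$ of $\h$. Averaging $\lambda^{-is}\Delta_\varphi^{is}\eta$ over $s$, we see that it is within $o(1)$ of $\h_\lambda$.

The same argument works with $\h$ and $\K$ exchanged. So the projections onto $\h_\lambda$ and $\K_\lambda$ differ by $o(1)$ in norm, uniformly in $\lambda$. In particular their ranks are eventually equal. The polar part of their product commutes with $J$, and it carries the frame $(e_i)$ to a frame $(e_i')$ of $\K$ with the same weights and with $\max_i\|e_i-e_i'\|\to0$. Its $q$-core $Y'$ exists, and $\la\Omega,L_{Y,Y'}\Omega\ra\to0$.

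\medskip\noindent\emph{Step 5: the cores are conjugate.}
Among all frames of $\K$ with these weights, choose one which minimizes the bottom $\delta^2$ of the spectrum of $L=L_{Y,Y'}$ on $L^2(\M)$. Then $\delta\to0$.

A unit vector $\eta$ with $\la\eta,L\eta\ra\to0$ is tame by Lemma \ref{lem:motion}(1). By \eqref{eq:wick1} with $z'=X'$, it is within $o(1)$ of $\C\Omega$. Hence $\delta^2$ is a simple eigenvalue, with a unit eigenvector $\xi=\Omega+o(1)$. As $L$ commutes with $\Delta_{\varphi,\psi}^{is}$, we have $\Delta_{\varphi,\psi}\xi=\nu\xi$ for some $\nu>0$. So $u_s\Omega=\nu^{is}\Omega+o(1)$, uniformly in $s$. Also $\nu\to1$, because $\nu^{1/2}\la\xi,\Omega\ra=\la\xi,\Omega_\varphi\ra$.

By the choice of frame, the real part of the trace of the matrix $(\la Y_k\xi,\xi Y_j'\ra)_{\lambda_k=\lambda_j=\lambda}$ cannot be increased by multiplying it by a unitary matrix. (For $\lambda=1$ the matrix is real, and we use orthogonal matrices.) So it is positive. By Step 4 it is within $o(1)$ of a unitary, and hence of the identity. The vectors $d_j$ of different weights are orthogonal, being eigenvectors of $\Delta_{\varphi,\psi}$. Thus Lemma \ref{lem:motion} applies, with $\sigma\to0$ and $\delta_\infty\to0$.

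Suppose that $\delta>0$ along a subsequence. Parts (2) and (3) of that lemma give an index $j$ such that, with $\eta=d_j/\|d_j\|$ and $\lambda=\lambda_j$,
\begin{equation}\label{eq:eta}
\|(\Lambda-q)\eta\|\to0,\qquad\eta\text{ is asymptotically orthogonal to }\h_\lambda.
\end{equation}
We have $\Delta_{\varphi,\psi}\eta=\lambda\nu\eta$. So $\eta=wk\Omega$, where $k\geq0$ is affiliated with the centralizer of $\psi$, and $w$ is a partial isometry with $\Omega_\varphi w=(\lambda\nu)^{1/2}w\Omega$.

By the pigeonhole principle we may choose $B\to\infty$, as slowly as we wish, with $\|\eta1_{(B,B^2]}(k)\|\to0$. Put
\[\eta_1=\eta1_{[0,B]}(k),\qquad e=1_{(B^2,\infty)}(k),\qquad\eta_2=\eta e.\]
Then $\eta_1=x\Omega$ with $\|x\|\leq B$, and $\psi(e)\leq B^{-4}$. If $B$ grows slowly enough, $\Lambda\eta_1=\Lambda_Y\eta_1+o(1)=Q\eta_1+o(1)$. Also $\|(\Lambda\eta_1)e\|\leq CB\psi(e)^{1/2}\to0$. Therefore
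\begin{equation}\label{eq:eta2}
\la\eta_2,\Lambda\eta_2\ra=q\|\eta_2\|^2+o(1).
\end{equation}

We claim that $\eta_2\to0$. Otherwise, normalize it. Its right state is supported on $e$ and its left state on $wew^*$, and both $\psi(e)$ and $\varphi(wew^*)$ tend to $0$. Splitting the spectrum of $\Delta_\psi$ at $1$, we can write every unit vector of $\C\Omega\oplus\K$ as $x\Omega+\Omega x'$ with $\|x\|,\|x'\|\leq C$. So $|\eta_2|=e|\eta_2|e$ is asymptotically orthogonal to $\C\Omega\oplus\K$, and
\[\la|\eta_2|,\Lambda_{Y'}|\eta_2|\ra\leq q^2+o(1).\]
Let $\zeta$ be the vector attached to $\eta_2$ in Lemma \ref{lem:fusion}. In the same way, $\la|\zeta|,\Lambda_Y|\zeta|\ra\leq q^2+o(1)$. Applying \eqref{eq:fus1} to $\zeta$ gives $\la\zeta,\Lambda_Y\zeta\ra\leq|q|+o(1)$. Applying it to $\eta_2$ then gives $\la\eta_2,\Lambda\eta_2\ra^2\leq|q|^3+o(1)$. This contradicts \eqref{eq:eta2} and proves the claim.

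So $\eta=\eta_1+o(1)$ and $(Q-q)\eta\to0$. Moreover, if $B$ grows slowly enough,
\[\Delta_\varphi^{is}\eta=(\Delta_{\varphi,\psi}^{is}\eta)u_s^*=\lambda^{is}\eta+o(1)\]
uniformly in $s$. Hence $\eta$ is within $o(1)$ of $\h_\lambda$, contrary to \eqref{eq:eta}.

Thus $\delta=0$ eventually. By Lemma \ref{lem:motion}(1) the states of $\xi$ are exactly $\varphi$ and $\psi$. So $\xi=u\Omega$ for a unitary $u$ with $\psi=\varphi\circ\Ad u$. By \eqref{eq:L}, $Y_iu=uY_i'$ for all $i$. This contradicts the choice of our sequence.
\end{proof}

\noindent\textbf{\textit{Proof of Theorem \ref{thm:main}.}}
Only necessity needs proof. Identify the two factors. By Proposition \ref{prop:unique}, after a unitary conjugation we have $\varphi=\psi$ and $Y=Y'$. The two cores have the same weights and the same value of $\chi$, so $p=q$ by Proposition \ref{prop:core}(5).

The operator $S$ of \eqref{eq:S} depends only on $Y$, and it commutes with $J$ and $\Delta^{is}$. It is within $O(\varepsilon)$ of both $Q-q$ and $Q'-q$. Let $\mathsf E$ be its spectral subspace for $[-\kappa^2/2,\kappa^2/2]$. The projection onto $\mathsf E$ is within $O(\varepsilon)$ of the projections onto $\h$ and onto $\K$, and all three commute with $\Delta^{is}$. Hence $\Delta$ has the same eigenvalues, with the same multiplicities, on $\h$, $\mathsf E$ and $\K$. So $U$ and $V$ are equivalent. \qed

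\medskip
\noindent\textbf{\textit{Proof of Theorem \ref{thm:out}.}}
Let $\iota:\h\to\mathsf E$ be the polar part of the orthogonal projection. Since $S$ is independent of the frame, $\iota$ commutes with $J$, with $\Delta^{is}$ and with second quantizations.

Apply Proposition \ref{prop:unique} to the standard description of $\M$ and its image under a given automorphism. We find in the same outer class an automorphism $\Theta$ which preserves $\varphi$ and carries $Y$ to the core of another frame. Its unitary implementation commutes with $S$, $J$ and $\Delta^{is}$. So it preserves $\mathsf E$, and $\iota^{-1}\Theta\iota\in O(\hr)^U$.

For uniqueness, let $\mathcal G$ be the group of unitaries $u$ in the centralizer of $\varphi$ with $u\mathsf Eu^*=\mathsf E$. Let $\mathsf E_0$ be the span of the $Y_i\Omega_\varphi$. By Proposition \ref{prop:core}(2) and a dimension count, $\mathsf E_0$ is the spectral subspace of $\Delta|_{\mathsf E}$ for $[R^{-1},R]$. So for $u\in\mathcal G$ the tuple $Y'=uYu^*$ is the core of another frame, and $L_{Y,Y'}(u^*\Omega_\varphi)=0$.

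By Proposition \ref{prop:core}(4), $u^*\Omega_\varphi$ is within $O(\varepsilon^{1/2})$ of $\C\Omega_\varphi$. Unit vectors of $\mathsf E_0$ come from uniformly bounded operators on either side, so $\|\Ad u|_{\mathsf E_0}-1\|\leq C\varepsilon^{1/2}<1$. A group of unitaries with this property is trivial. Thus $u$ commutes with $Y$, so $L_Y(u\Omega_\varphi)=0$ and $u$ is a scalar.

The representatives $\Theta$ form a group, which contains the second quantizations. So $[\Theta]\mapsto\iota^{-1}\Theta\iota$ is a homomorphism, and it is a left inverse of second quantization. As a map on $\Aut(\M)$, its graph is the projection of a closed subset of $\Aut(\M)\times O(\hr)^U\times\mathcal U(\M)$. It is therefore a Borel homomorphism between Polish groups, and hence continuous. \qed

\end{document}
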